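# Property (T) for random groups from cut estimates: the critical density 1/4 and the square, heptagonal and triangular thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that random groups in Gromov's density model have Kazhdan's property (T) at the critical density 1/4. We show that the threshold density for (T) is exactly 3/8 in the square model and exactly 2/7 in the heptagonal model. In the triangular model, (T) appears at the moment when the last unused generator enters a relator. The proofs of (T) adapt the layer-by-layer cut estimates that Ardickas and Bloznelis used for connectivity of superpositions of random graphs.

## 1. Introduction

Let $S$ be a set of $n\ge2$ generators, let $S^\pm$ be the set of $2n$ letters, and put $q=2n-1$. Let $G(n,k,N)$ be the group presented by $N$ independent uniformly random cyclically reduced words of length $k$. *Density $d$* means $N=\lfloor q^{dk}\rfloor$.

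In *Gromov's model*, $n$ is fixed and $k\to\infty$. In the *$k$-gonal model*, $k$ is fixed and $n\to\infty$. We write a.a.s. for "with probability tending to 1".

Our results also hold if the relators are required to be distinct. Indeed, (T) passes to quotients, and in the ranges where we disprove (T) the relators are a.a.s. distinct.

### Previous results

**Gromov's model.** Żuk [Ż] and Kotowski–Kotowski [KK] proved (T) for $d>1/3$. Ashcroft [As2] gives failure of (T) for $d<1/4$. Oppenheim [Op] recently proved (T) for $d>1/4$, and states that the case $d=1/4$ remains open.

**Square model ($k=4$).** Odrzygóźdź [Od1] proved that (T) fails for $d<3/8$. Orlef and Odrzygóźdź [OO] recently proved that it holds for $d>5/12$.

**Other fixed lengths.** For $k=6$ the threshold is $1/3$ [Od1]. For $k\ge8$, Ashcroft [As1] proved (T) for $d>\lceil k/3\rceil/k$; see also Montee [Mo]. For $k=7$, [As2] gives failure for $d<3/14$.

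**Triangular model ($k=3$).** Antoniuk, Łuczak and Świątkowski [ALŚ] showed that the threshold for $N$ has order $n\log n$, with unused generators as the obstruction below it. De Laat and de la Salle [LS] proved (T) for $N\ge(1+\varepsilon)n\log n$.

### New results

**Theorem A.** For each $n\ge2$ there is a constant $C$ such that, if
$$N\ge C\,\frac{(2n-1)^{k/4}}{k},$$
then $G(n,k,N)$ a.a.s. has (T) as $k\to\infty$. In particular, random groups in Gromov's model have (T) at density exactly $1/4$.

For $k\ge4$ define
$$D_k=\begin{cases}(k+2)/4,&k\text{ even},\\ (k+1)/4,&k\equiv3\pmod 4,\\ (5k+11)/20,&k\equiv1\pmod 4.\end{cases}$$
Note that $D_k<\lceil k/3\rceil$ for every $k\neq6$.

**Theorem B.** For each $k\ge4$ there is a constant $C$ such that, if $N\ge Cn^{D_k}$, then $G(n,k,N)$ a.a.s. has (T) as $n\to\infty$.

**Theorem C.** If $k\in\{4,6,7\}$ and $d<D_k/k$, then a random $k$-gonal group at density $d$ a.a.s. does not have (T).

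Theorem C is new for $k=7$. The same proof recovers the cases $k=4,6$ of [Od1].

**Corollary.** The threshold density for (T) is $3/8$ in the square model and $2/7$ in the heptagonal model.

**Theorem D.** Add random relators of length 3 one at a time. Let $\tau$ be the first time at which every generator has occurred. A.a.s., $\tau$ is also the first time at which the group has (T). Consequently, if $N=\frac n3(\log n+c+o(1))$, then
$$\mathbb P\big(G(n,3,N)\text{ has (T)}\big)\to \exp(-e^{-c}).$$

Hoffman, Kahle and Paquette [HKP] proved an analogue of Theorem D for random 2-complexes. We do not claim that the order of $N$ in Theorem A is optimal, nor that $D_k$ is optimal for $k=5$ or $k\ge8$.

### Method

Ardickas and Bloznelis [AB] study a union of $m$ independent random graphs, called *layers*, on $n$ vertices. Edges within a layer are dependent. They estimate how one whole layer meets a fixed cut, multiply over layers, and sum over cuts. The governing parameter is $m\kappa/n$, where $\kappa$ is the mean number of non-isolated vertices of a layer.

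We apply this scheme to graphs whose vertices are words.

- In Theorem A, a layer is one relator with all its $k$ cyclic shifts. Counting the size of the layer gains the factor $k$ that reaches the critical density.
- In Theorem B, a layer is a family of relators with a common prefix.
- In Theorem D, $\kappa=3$, and the parameter $\log n-3N/n$ has the same form as in [AB].

Grothendieck's inequality turns cut estimates into estimates for Hilbert-valued functions, as in work of Guédon and Vershynin [GV] on sparse networks. We apply these to harmonic cocycles. The use of harmonic cocycles together with words of a quarter of the relator length is due to Oppenheim [Op]. Diagrams made of several relators, different from ours, are used in [OO].

## 2. Tools

Let $\pi$ be an orthogonal representation of $G=\langle S\mid R\rangle$ on a real Hilbert space $\mathcal H$. A *cocycle* is a map $b:G\to\mathcal H$ with $b(gh)=b(g)+\pi(g)b(h)$. It satisfies $b(g^{-1})=-\pi(g)^{-1}b(g)$. The function $\|b(\cdot)\|$ is subadditive and invariant under inversion. We call $b$ *harmonic* if $\sum_{s\in S^\pm}b(s)=0$.

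**Lemma 1 (Shalom).** If $G$ does not have (T), then it has a nonzero harmonic cocycle.

*Proof.* By [Sh], a finitely generated group without (T) has a representation with nonzero reduced first cohomology. So some cocycle $b\ne0$ is orthogonal in $\mathcal H^{S^\pm}$ to all coboundaries. For every $v\in\mathcal H$,
$$0=\sum_s\langle b(s),\pi(s)v-v\rangle=-2\Big\langle\sum_sb(s),v\Big\rangle.\qquad\square$$

**Grothendieck's inequality** (see [Pi]). If $M$ is a real matrix and $x_u,y_w$ are Hilbert-space vectors of norm at most 1, then
$$\Big|\sum M_{uw}\langle x_u,y_w\rangle\Big|\le2\max_{\xi_u,\eta_w=\pm1}\Big|\sum M_{uw}\xi_u\eta_w\Big|.\tag{1}$$

The *vector* of a directed edge from $g$ to $gs$ in the Cayley graph is $b(gs)-b(g)=\pi(g)b(s)$. Reversing an edge changes the sign of its vector, and the vectors along a closed path sum to zero.

Suppose a path reads $t_0\cdots t_g$ and has edge vectors $v_0,\dots,v_g$. For any $0\le a<g$,
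$$\langle v_0,v_g\rangle=\langle x,y\rangle,\qquad x=\pi(t_0\cdots t_a)^{-1}b(t_0),\quad y=\pi(t_{a+1}\cdots t_{g-1})b(t_g).\tag{2}$$
Here $x$ depends only on $t_0,\dots,t_a$, and $y$ depends only on $t_{a+1},\dots,t_g$. If $b$ is harmonic, then $y$ averages to zero as $t_g$ ranges over $S^\pm$.

## 3. The critical density: proof of Theorem A

Constants in this section may depend on $n$. Put $\varepsilon=1/(200n)$. For $1\le g\le k/2$ put
$$\varepsilon_g=\varepsilon\max\{q^{(2g-k)/16},\,1/k\}.$$
Since $q\ge3$,
$$\sum_g\varepsilon_g\le\varepsilon\Big(\frac1{1-3^{-1/8}}+\frac12\Big)<9\varepsilon.\tag{3}$$

**Step 1: subwords of one relator.** For letters $s,t$, let $P(s,t)=1/q$ if $t\neq s^{-1}$, and $P(s,t)=0$ otherwise. This symmetric stochastic matrix has norm $1/q$ on mean-zero functions. Hence $P^m(s,t)=1/(2n)+O(q^{-m})$.

A specified cyclic subword of a random relator equals a given reduced word $t_1\cdots t_m$ with probability
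$$q^{-(m-1)}P^{k-m+1}(t_m,t_1)/\operatorname{tr}P^k.$$
So for $m\le4k/5$, its law has density $1+O(q^{-k/5})$ with respect to the uniform law on reduced words.

**Step 2: the cut estimate.** Fix $1\le g\le k/2$ and let $a=\lfloor g/2\rfloor$. A *window* is a cyclic subword $t_0\cdots t_g$ of a relator. Counted by position, there are $Nk$ windows. To each we associate
$$u=t_0\cdots t_a,\qquad w=t_a\cdots t_g.$$

Let $\eta$ be a function on reduced words of length $g-a+1\ge2$. Define $\eta^\circ(w)$ to be $\eta(w)$ minus the average of $\eta$ over the $q$ reduced words that agree with $w$ before the last letter. For a function $\xi$ on reduced words of length $a+1$, define the bilinear form
$$B_g(\xi,\eta)=\frac1{Nk}\sum_{\text{windows}}\xi(u)\,\eta^\circ(w).$$
We claim that if $C$ is large, then a.a.s.
$$|B_g(\xi,\eta)|\le\varepsilon_g\quad\text{for all }1\le g\le k/2\text{ and all }\{\pm1\}\text{-valued }\xi,\eta.\tag{4}$$

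Fix $g,\xi,\eta$. Split the $k$ starting positions into four intervals of length at most $\lceil k/4\rceil$, and fix one interval. For large $k$, the windows of a relator that start in this interval lie in one cyclic subword of length at most $4k/5$.

Suppose first that these $N$ subwords are independent uniform reduced words. Reveal their letters in order. The terms $\xi(u)\eta^\circ(w)$ are then martingale differences bounded by 2, and there are at most $Nk$ of them. By Azuma's inequality, their sum exceeds $\varepsilon_gNk/4$ in absolute value with probability at most $2\exp(-\varepsilon_g^2Nk/128)$.

By Step 1, passing to the true law multiplies this probability by at most $\exp(O(Nq^{-k/5}))$. Since $\varepsilon_g^2Nk\ge\varepsilon^2N/k$, summing over the four intervals gives, for large $k$,
$$\mathbb P\big(|B_g(\xi,\eta)|>\varepsilon_g\big)\le8\exp(-\varepsilon_g^2Nk/200).$$
There are at most $\exp(C_1q^{g/2})$ pairs $(\xi,\eta)$, where $C_1=C_1(n)$. Moreover,
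$$\varepsilon_g^2Nk\ge\varepsilon^2Cq^{g/4+k/8}\ge\varepsilon^2C\max\{q^{g/2},q^{k/8}\}.$$
Taking $C\ge400C_1/\varepsilon^2$, the union bound proves (4).

Also, by the law of large numbers over the $N$ relators, a.a.s. each generator and its inverse together occupy at least a fraction $1/(2n)$ of all $Nk$ positions.

**Step 3: there is no harmonic cocycle.** Assume these events hold and (T) fails. Take a harmonic cocycle with $\max_s\|b(s)\|=1$. Each relator gives edge vectors $v_i$, indexed by $i\in\mathbb Z/k$. Let $c_g$ be the average of $\langle v_i,v_{i+g}\rangle$ over all $i$ and all relators. Then
$$c_0\ge\frac1{2n},\qquad c_g=c_{k-g},\qquad\sum_{g=0}^{k-1}c_g=0.\tag{5}$$

Harmonicity gives
$$\sum_{t\ne s^{-1}}\pi(s)b(t)=-\pi(s)b(s^{-1})=b(s).$$
Thus averaging the last edge vector of a window over its $q$ possible last letters gives $1/q$ times the preceding edge vector. Regard the vectors in (2) as functions $x(u)$ and $y(w)$. It follows that
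$$\frac1{Nk}\sum_{\text{windows}}\langle x(u),y^\circ(w)\rangle=c_g-\frac{c_{g-1}}q.$$
By (1) and (4), $c_g\ge c_{g-1}/q-2\varepsilon_g$.

The negative parts $c_g^-=\max\{-c_g,0\}$ therefore satisfy $c_0^-=0$ and $c_g^-\le c_{g-1}^-/3+2\varepsilon_g$. Summing and using (3) gives $\sum_{1\le g\le k/2}c_g^-\le27\varepsilon$. Now (5) gives
$$0\ge\frac1{2n}-54\varepsilon>0,$$
a contradiction. $\square$

## 4. Fixed relator length: proof of Theorem B

Constants in this section may depend on $k$. Put $j=\lfloor(k+2)/4\rfloor$ and
$$r=\begin{cases}1,&k=4j-2\text{ or }4j-1,\\2,&k=4j,\\5,&k=4j+1.\end{cases}$$
Then $D_k=j+1-1/r\ge3/2$.

### 4.1 A finite obstruction

Let $\Theta$ be the graph formed by the following internally disjoint directed paths: a *spine* of $j+1$ edges from $o$ to $o'$, and $r$ *return paths* of $k-j-1$ edges from $o'$ to $o$. It has $r$ directed $k$-cycles. For the square model, $\Theta=K_{2,3}$.

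Call two distinct edges *close* if they are the first and last edges of a path with at most $2j$ distinct edges, ignoring directions.

**Lemma 2.** There is $\varepsilon_0>0$ such that no family of Hilbert-space vectors $(V_e)_{e\in E(\Theta)}$ satisfies all of the following:

1. $|\|V_e\|^2-1|\le\varepsilon_0$ for every $e$;
2. $|\langle V_e,V_{e'}\rangle|\le\varepsilon_0$ whenever $e,e'$ are close;
3. the vectors sum to zero around each directed cycle.

*Proof.* By compactness of bounded closed sets of Gram matrices, it suffices to rule out the case $\varepsilon_0=0$.

If $k\le4j-1$, all pairs of edges are close. The vectors are then orthonormal and cannot sum to zero.

Otherwise, number the edges of a directed cycle $1,\dots,k$, starting with the spine. Take the inner product of the relation $\sum_lV_l=0$ with $V_i$.

- If $k=4j$, this gives $\langle V_1,V_{2j+1}\rangle=-1$.
- If $k=4j+1$, the numbers $\gamma_i=\langle V_i,V_{i+2j}\rangle$ satisfy $\gamma_i+\gamma_{i-2j}=-1$, with indices modulo $k$. Iterating $k$ times, with $k$ odd, gives $\gamma_i=-1/2$ for all $i$.

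Edge 1 is common to all $r$ cycles, and edge $2j+1$ is the $j$-th edge of a return path. The $j$-th edges of different return paths are close, through $o'$. Their $r$ vectors are therefore orthonormal. Bessel's inequality for $V_1$ gives $1\ge2$ if $k=4j$, and $1\ge5/4$ if $k=4j+1$. $\square$

### 4.2 A uniform bound on cocycles

Call a cocycle *normalized* if $\frac1n\sum_{s\in S}\|b(s)\|^2=1$.

**Lemma 3.** If $N\ge n^{3/2}$, then a.a.s. every normalized cocycle satisfies $\|b(s)\|\le K:=\sqrt2(k-1)^3$ for all $s\in S$.

*Proof.* Consider $\emptyset\ne B\subseteq A\subseteq S$ with $|A|\le\min\{n/2,\ n^{1/3}|B|\}$. Say that a relator *crosses* $(A,B)$ if its first letter is in $B^\pm$ and all its other letters are outside $A^\pm$.

One relator crosses with probability at least $2|B|(n-1)^{k-1}/(2n)^k\ge c|B|/n$. There are at most $(2n+1)^{\beta n^{1/3}}$ pairs with $|B|=\beta$. So the probability that some pair is not crossed is at most
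$$\sum_{\beta\ge1}\exp\big(\beta n^{1/3}\log(2n+1)-c\beta n^{1/2}\big)=o(1).$$

Assume every pair is crossed. Let $A_i=\{s\in S:\|b(s)\|>\sqrt2(k-1)^i\}$, so that $|A_0|\le n/2$. By subadditivity, no relator crosses $(A_i,A_{i+1})$. Hence $|A_i|>n^{1/3}|A_{i+1}|$ whenever $A_{i+1}\ne\emptyset$. This forces $A_3=\emptyset$. $\square$

### 4.3 Independent layers

Fix $\varepsilon\in(0,1)$ with $6\varepsilon K^2\le\varepsilon_0$. Let $\lambda$ be a large constant, chosen below.

Use only the first $\mathrm{Poisson}(N/2)$ terms of an infinite sequence of random relators. A.a.s. these are among the first $N$. Sort them by their prefix $p$ of length $j+1$. The resulting families are independent, and their sizes are Poisson with means at least $cNn^{-j-1}\ge cCn^{-1/r}$.

For large $n$, each family therefore has at least $r$ members with probability at least $(cC)^r/(2\,r!\,n)$. Choose $C$ so that this is at least $\lambda/n$. By independent thinning, retain each reduced prefix $p$ with probability exactly $\lambda/n$, and only when its family has at least $r$ members.

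The first $r$ members of a retained family label the edges of $\Theta$ by letters, with $p$ on the spine. We call this labelling a *layer*. The expected number of layers is $\mu=2\lambda q^j$. Let $\nu$ be the measure on labellings that gives mass $1/\mu$ to each layer.

The expectation $\rho$ of $\nu$ is the law of a uniform reduced prefix with $r$ independent uniform cyclically reduced completions. It is within $O(1/n)$ in total variation of the uniform law on all labellings of $\Theta$. Write $\mathbb E_0$ for expectation under that uniform law.

For any set $E$ of labellings, $\mu\nu(E)$ is a sum of independent Bernoulli variables with total mean at most $\mu$. Chernoff's bound gives
$$\mathbb P\big(|\nu(E)-\rho(E)|>\varepsilon\big)\le2e^{-\varepsilon^2\mu/3}.$$

Let $I,I'$ be disjoint sets of at most $j$ edges of $\Theta$. Let $\xi,\eta$ be $\{\pm1\}$-valued functions of the labels on $I$ and $I'$ respectively. There are $O(4^{(2n)^j})$ choices in all. Apply the last bound to the sets $\{\xi\eta=1\}$ and $\{\xi\eta=-1\}$. If $\lambda$ is large, the union bound shows that a.a.s., for all these choices,
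$$\Big|\int\xi\eta\,d\nu-\mathbb E_0\,\xi\eta\Big|\le3\varepsilon.\tag{6}$$

### 4.4 Conclusion

Assume that (6) and the conclusion of Lemma 3 hold, and that (T) fails. Take a normalized harmonic cocycle $b$.

Each layer defines a label-preserving map from $\Theta$ to the Cayley graph with $o\mapsto1$. It therefore assigns a vector to every edge $e$ of $\Theta$. As a function of the layer, this vector is an element $V_e\in L^2(\nu;\mathcal H)$. These elements satisfy condition 3 of Lemma 2.

Every real function bounded by 1 on a finite set is an average of sign functions. So (6) with $\eta\equiv1$ gives
$$|\|V_e\|^2-1|\le3\varepsilon K^2.$$

If $e,e'$ are close, split their path into two nonempty parts $I,I'$ of at most $j$ edges each. By (2), $\langle V_e,V_{e'}\rangle=\pm\int\langle x,y\rangle\,d\nu$. Here $x$ and $y$ depend on the labels on $I$ and $I'$ respectively, and have norm at most $K$. Harmonicity gives $\mathbb E_0\langle x,y\rangle=0$. Hence (1) and (6) give
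$$|\langle V_e,V_{e'}\rangle|\le6\varepsilon K^2.$$
This contradicts Lemma 2. $\square$

## 5. The triangular hitting time: proof of Theorem D

A relator avoids a fixed set of $\beta$ generators with probability $1-3\beta/n+O_\beta(n^{-2})$. At time $\frac n3(\log n+c+o(1))$, the $\beta$-th factorial moment of the number of unused generators therefore tends to $e^{-c\beta}$. This number is thus asymptotically Poisson with mean $e^{-c}$, which gives the limit law for $\tau$. In particular, a.a.s.
$$m_0:=\lceil0.3\,n\log n\rceil\le\tau\le m_1:=\lceil n\log n\rceil.$$

Before time $\tau$ the group maps onto $\mathbb Z$, so it does not have (T). It remains to prove (T) at time $\tau$.

Call the first $m_0$ relators *early*, and let $\nu$ be their empirical distribution. Call a generator *light* if it occurs in fewer than $0.01\log n$ early relators, and *heavy* otherwise. Write $\mathbb E_0$ for expectation over independent uniform letters.

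**Lemma 4.** There is an absolute constant $\alpha>0$ such that a.a.s. the following hold.

- (a) None of the first $m_1$ relators has light generators in two positions.
- (b) Among the first $m_1$ relators, no generator shares relators with two different light generators.
- (c) If $A\subseteq S$ and $|A|\le\alpha n$, then at most $10^{-5}|A|\log n$ early relators have two or more positions in $A^\pm$.
- (d) Every generator occurs in at most $10\log n$ early relators.
- (e) For sign functions $\xi,\eta$ of the letters in two different positions, $\int\xi\eta\,d\nu=\mathbb E_0\,\xi\eta+o(1)$ uniformly.

*Proof.* Condition on at most two of the relators, and fix $\beta\in\{1,2\}$ generators. The number of other early relators containing one of them is binomial with mean $(0.9\beta+o(1))\log n$. By Chernoff's bound, all $\beta$ generators are light with probability at most
$$n^{-\beta(0.9-0.01(1+\log90))+o(1)}\le n^{-0.8\beta}.$$
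A relator repeats a generator with probability $O(1/n)$, and two relators share a generator with probability $O(1/n)$. So the expected number of violations of (a) or (b) is
$$O\big(m_1n^{-1.6}+m_1n^{-1.8}+m_1^2n^{-2.6}\big)=o(1).$$

For (c), one relator has two positions in $A^\pm$ with probability at most $4(|A|/n)^2$. Let $A\neq\emptyset$ and $t=10^{-5}|A|\log n$. The probability that at least $t$ early relators do so is at most
$$\Big(\frac{4e\,m_0|A|^2}{n^2t}\Big)^t\le(4\cdot10^5\alpha)^t\le n^{-2|A|},$$
provided $\alpha$ is small. Summing over $A$ proves (c).

Part (d) follows from Chernoff's bound. For (e), the law of a relator is within $O(1/n)$ of uniform in total variation. Apply Hoeffding's inequality and a union bound over the $e^{O(n)}$ pairs $(\xi,\eta)$, using $m_0/n\to\infty$. $\square$

Assume these properties, and suppose the group at time $\tau$ has a normalized harmonic cocycle $b$. Put
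$$A_i=\{s\in S:\|b(s)\|>2^i\alpha^{-1/2}\},$$
so that $|A_0|\le\alpha n$. A relator with a position in $A_{i+1}^\pm$ has another position in $A_i^\pm$. By (c), the number of heavy generators in $A_{i+1}$ is therefore at most
$$\frac{3\cdot10^{-5}|A_i|\log n}{0.01\log n}=0.003|A_i|.$$

A light generator in $A_{i+2}$ occurs in some relator, by the definition of $\tau$. Another position of that relator carries a generator of $A_{i+1}$, which is heavy by (a). By (b), different light generators give different heavy ones. Hence $|A_{i+2}|\le0.006|A_i|\le|A_i|/100$, and
$$\frac1n\sum_{s\in S}\|b(s)\|^3\le\alpha^{-3/2}\Big(1+\sum_{i\ge0}64^{i+1}100^{-i}\Big)=O(1).$$
By (d), the third moment of $\|b\|$ at each position is also $O(1)$ under $\nu$.

Let $V_1,V_2,V_3\in L^2(\nu;\mathcal H)$ be the edge vectors of the early relators. Any two positions are cyclically consecutive, so (2) applies with $g=1$. Replace $x$ or $y$ by zero when its norm exceeds a constant $T$. By the third-moment bounds and Cauchy–Schwarz, this changes the means of $\langle x,y\rangle$ and $\|y\|^2$ by $O(T^{-1/2})$, under both $\nu$ and $\mathbb E_0$.

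Apply (e) and (1) to the truncated functions. Using normalization and harmonicity, we obtain
$$\langle V_i,V_l\rangle=\delta_{il}+O(T^{-1/2})+T^2\,o(1).$$
For large $T$, and then large $n$, this contradicts $V_1+V_2+V_3=0$. Lemma 1 completes the proof. $\square$

## 6. The matching lower bounds: proof of Theorem C

We use the antipodal walls of Ollivier and Wise [OW]. They may cross themselves at these densities. We show that they are nevertheless quasi-isometrically embedded, and that this suffices.

Fix $k\in\{4,6,7\}$ and $D=kd<D_k$. Let $X$ be the universal cover of the presentation complex. We distinguish a *side* of a polygonal face from the edge of $X$ to which it maps. Fix a generator $s_*$. Edges labelled $s_*$ are *red*, and all other edges are *black*.

We use two known facts.

- By Ashcroft and Roney-Dougal [AR, §3], for $d<1/2$, a.a.s. every reduced van Kampen diagram $\Delta$ satisfies $|\partial\Delta|\ge\frac58(1-2d)k|\Delta|$. Thus closed paths of length $\ell$ bound diagrams with $O(\ell)$ faces, and the Cayley graph is $\delta$-hyperbolic. Both constants depend only on $k$ and $d$.
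- In a $\delta$-hyperbolic space, a path that is quasi-geodesic on all intervals of a sufficiently large fixed length is globally quasi-geodesic. Two quasi-geodesics with the same endpoints stay a bounded distance apart. All constants depend only on $\delta$ and the original quasi-geodesic constants [CDP, Ch. 3].

### 6.1 Counting edges

The next lemma is a variant of the counting arguments in [Ol, Od2].

**Lemma 5.** For fixed $M$, a.a.s. every set $Y$ of at most $M$ faces of $X$ is incident to at least $k|Y|-\lfloor D|Y|\rfloor$ distinct black edges.

*Proof.* Consider an ordered tuple of $p\le M$ different relators. Call a position *old* if its generator is $s_*$ or occurs earlier in the tuple. The probability of at least $c$ old positions is $O(n^{-c})$, and there are $O(n^{Dp})$ tuples. So a.a.s. every such tuple has at most $Dp$ old positions.

Order the relators borne by $Y$ by their multiplicities $m_1\ge\dots\ge m_p$. Let $\kappa_i$ be the number of old positions in the $i$-th. Then $\sum_{i\le p'}\kappa_i\le Dp'$ for every $p'\le p$. Summation by parts gives $\sum_i m_i\kappa_i\le D|Y|$.

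The sides at the remaining positions map to distinct black edges. Indeed, different such positions carry different generators. Sides at the same position of the same relator in different faces map to different edges, because $G$ acts freely on edges. $\square$

Put $\sigma=1$ for $k=4,6$, and $\sigma=2$ for $k=7$. Subdivide each edge into $\sigma$ unit edges of the same colour, obtaining a complex $X'$. Its faces have $2h$ sides, where $h=2,3,7$ respectively. In each case
$$h+1=2\sigma D_k.$$

We use mod 2 chains made of half-edges of $X'$. A chain or path *touches* an edge or side if it contains at least one of its halves.

**Lemma 6.** Assume the conclusion of Lemma 5, and let $1\le|Y|\le M$. For each $f\in Y$, let $z_f$ be a set of half-sides of $f$ touching at least $h+1$ sides. Suppose the mod 2 image $z$ of $\sum_f z_f$ in $X'$ touches $\beta$ black edges and $\rho$ red edges. Then
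$$\beta-\rho\ge2\sigma\big(D_k|Y|-\lfloor D|Y|\rfloor\big)\ge2\sigma(D_k-D)|Y|.$$
In particular, $\beta-\rho\ge4$ when $k=7$.

*Proof.* Let $n_e$ be the number of sides of faces in $Y$ that map to $e$. Let $t_e\le n_e$ be the number of these that are touched.

If $e$ is black and $n_e\ge1$, then
$$t_e-2(n_e-1)\le\mathbf 1[z\text{ touches }e].$$
This is clear for $n_e=1$, and the left side is nonpositive for $n_e\ge2$. If $e$ is red, then
$$t_e-2n_e\le-\mathbf 1[z\text{ touches }e].$$
Let $E$ be the number of black edges of $X'$ incident to $Y$. Summing over edges gives
$$\beta-\rho\ge(h+1)|Y|-2(\sigma k|Y|-E).$$
Lemma 5 gives $\sigma k|Y|-E\le\sigma\lfloor D|Y|\rfloor$. For the last assertion, $2|Y|-\lfloor D|Y|\rfloor$ is a positive integer. $\square$

Apply Lemma 6 to a mod 2 filling, with each $z_f$ a whole face boundary. It shows that a.a.s. every closed path of bounded length that is nonzero mod 2 has, mod 2, more black edges than red edges. For $k=7$ it has at least four edges, so $X$ has no loops.

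The *red line* is the bi-infinite path through the powers of $s_*$. Its subpaths of bounded length are simple, since there is no short red cycle. They are also geodesic. Indeed, suppose such a subpath has length $m$, and a geodesic with the same endpoints has $a$ black and $a'$ red edges. If their mod 2 sum is nonzero, then $a>m-a'$, which is impossible for a geodesic.

### 6.2 Walls

A *diameter* is a face of $X'$ together with a pair of opposite sides. Let $\Lambda$ be the multigraph whose vertices are the edges of $X'$, identified with their midpoints, and whose edges are the diameters. A *wall* is a component of $\Lambda$. Put $c=2\sigma(D_k-D)/h$.

**Lemma 7.** For fixed $\ell$, the following holds a.a.s. Let $P=(e_0,\dots,e_L)$ be a non-backtracking path in $\Lambda$ with $1\le L\le\ell$. Then every path $\gamma$ of length at most $h\ell$ from $e_0$ to $e_L$ in the 1-skeleton touches at least $cL$ black edges. If $k=7$, it touches at least four.

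In particular, $e_0\ne e_L$ and $\operatorname{dist}(e_0,e_L)\ge cL-1$. If $k=7$, this distance is at least 3.

*Proof.* We use induction on $L$. Proper subpaths of $P$ have distinct endpoints, so the $L$ diameters of $P$ are distinct.

Replace each diameter by one of the two half-boundaries of its face that join its ends. Together with $\gamma$, this gives a closed path of length $O(\ell)$. It has a mod 2 filling by $O(\ell)$ faces.

For each face $f$, let $z_f$ be the sum of its chosen half-boundaries, plus its whole boundary if $f$ is in the filling. Let $Y=\{f:z_f\ne0\}$, so that $|Y|=O(\ell)$. The image of $\sum_f z_f$ is $\gamma$ mod 2.

Suppose $f$ contains $p$ diameters of $P$. If $p\ge1$, then $z_f$ consists of $p$ disjoint arcs ending at the midpoints of $2p$ distinct sides. In particular $f\in Y$, so $|Y|\ge L/h$. We check that $z_f$ touches at least $h+1$ sides for every $f\in Y$.

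- If $p=0$, it touches all $2h$ sides.
- If $p$ is odd, the antipodal map exchanges $z_f$ with its complement. So $z_f$ has length $h$ and touches $h+p$ sides.
- If $p\ge2$ is even and $k\in\{4,6\}$, it touches at least $2p\ge4\ge h+1$ sides.
- If $p\ge2$ is even and $k=7$, we show below that every arc has length at least 3. Then $z_f$ touches at least $4p\ge8=h+1$ sides.

In the last case, suppose that two ends of diameters of $P$ are at distance at most 2 along $\partial f$. The same is true of their antipodes. At least one of these two pairs of sides is not the pair formed by the initial and final sides of $P$. The sides in that pair map to distinct edges, because relators are cyclically reduced and $X$ has no loops. These edges are therefore the endpoints of a proper subpath of $P$, and they are at distance at most 2. This contradicts the induction hypothesis.

Lemma 6 now gives both assertions. $\square$

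Take $\ell$ large. By the local-to-global principle, the red line and all non-backtracking paths in $\Lambda$ are quasi-geodesics, with constants depending only on $k$ and $d$. In particular, $s_*$ has infinite order. We may enlarge $\ell$ without changing these constants.

We claim that distinct edges of the red line lie in distinct walls. Otherwise, a non-backtracking path $(e_0,\dots,e_L)$ in $\Lambda$ joins two of them. It stays within distance $R=R(k,d)$ of the line. Put $L_1=\lceil(R+2)/c\rceil$.

- If $L<L_1$, join $e_L$ to $e_0$ along the line. This path touches no black edge.
- If $L\ge L_1$, join $e_{L_1}$ to the line by a shortest path, and continue along the line to $e_0$. This path touches at most $R+1<cL_1$ black edges.

In both cases the length of the path is bounded in terms of $k$ and $d$, since the line is quasi-geodesic. For large $\ell$ this contradicts Lemma 7, which proves the claim.

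Each wall meets each face in an even number of sides. Since $X'$ is simply connected, each wall is the edge set of a cut of its vertex set. Let $\Phi(x,y)$ be the number of walls whose cuts separate the vertices $x$ and $y$.

The function $\Phi$ is finite, because each edge lies in exactly one wall. It is $G$-invariant. It is a sum of cut pseudometrics, so it is conditionally of negative type. By the claim, $\Phi(1,s_*^m)=\sigma m$ for all $m\ge1$.

On a discrete group with (T), every function conditionally of negative type is bounded [BHV, Ch. 2]. Hence $G$ does not have (T). $\square$

## References

[AB] D. Ardickas, M. Bloznelis, *Connectivity threshold for superpositions of Bernoulli random graphs*, Discrete Math. 348 (2025), 114684.

[ALŚ] S. Antoniuk, T. Łuczak, J. Świątkowski, *Random triangular groups at density 1/3*, arXiv:1308.5867.

[AR] C. J. Ashcroft, C. M. Roney-Dougal, *On random presentations with fixed relator length*, arXiv:1711.07884.

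[As1] C. J. Ashcroft, *Property (T) in density-type models of random groups*, Groups Geom. Dyn. 17 (2023), 1325–1356.

[As2] C. J. Ashcroft, *Random groups do not have Property (T) at densities below 1/4*, arXiv:2206.14616.

[BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.

[CDP] M. Coornaert, T. Delzant, A. Papadopoulos, *Géométrie et théorie des groupes*, Lecture Notes in Math. 1441, Springer, 1990.

[GV] O. Guédon, R. Vershynin, *Community detection in sparse networks via Grothendieck's inequality*, Probab. Theory Related Fields 165 (2016).

[HKP] C. Hoffman, M. Kahle, E. Paquette, *Spectral gaps of random graphs and applications*, arXiv:1201.0425.

[KK] M. Kotowski, M. Kotowski, *Random groups and Property (T): Żuk's theorem revisited*, arXiv:1106.2242.

[LS] T. de Laat, M. de la Salle, *Banach space actions and $L^2$-spectral gap*, arXiv:1705.03296.

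[Mo] M. Montee, *Property (T) in $k$-gonal random groups*, arXiv:2104.01621.

[Od1] T. Odrzygóźdź, *Bent walls for random groups in the square and hexagonal model*, arXiv:1906.05417.

[Od2] T. Odrzygóźdź, *Nonplanar isoperimetric inequality for random groups*, arXiv:2104.13903.

[Ol] Y. Ollivier, *A January 2005 invitation to random groups*, Ensaios Matemáticos 10, 2005.

[OO] D. Orlef, T. Odrzygóźdź, *Random groups in the square model have property (T) at densities over 5/12*, arXiv:2609.24037.

[Op] I. Oppenheim, *The property (T) threshold for random groups and Banach fixed point properties*, arXiv:2609.21255.

[OW] Y. Ollivier, D. T. Wise, *Cubulating random groups at density less than 1/6*, Trans. Amer. Math. Soc. 363 (2011).

[Pi] G. Pisier, *Grothendieck's theorem, past and present*, Bull. Amer. Math. Soc. 49 (2012).

[Sh] Y. Shalom, *Rigidity of commensurators and irreducible lattices*, Invent. Math. 141 (2000).

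[Ż] A. Żuk, *Property (T) and Kazhdan constants for discrete groups*, Geom. Funct. Anal. 13 (2003).
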